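\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\dist}[1]{\lVert#1\rVert_{\mathbb{T}}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\An}{\mathcal{C}^\omega_\delta}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Continuity of the Lyapunov exponents]{Continuity of the Lyapunov exponents of analytic quasi-periodic cocycles: all dimensions, all frequencies, and the optimal modulus}
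\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that all Lyapunov exponents of analytic $M_m(\C)$-valued cocycles over translations of $\T^d$ are continuous in the cocycle for every frequency, and jointly continuous at every ergodic frequency. There is no restriction on $d$, on $m$, or on the singularities. We also obtain a modulus of continuity, explicit in the small divisors, which needs no gap in the Lyapunov spectrum. For $d=1$ it is optimal up to constants for every irrational frequency; in particular, H\"older continuity holds exactly when the partial quotients have bounded averages. For every $d$ it gives the optimal log-H\"older exponent. Applications include Jacobi operators at critical energies.
\end{abstract}

\maketitle

\section{Introduction} \label{sec_intro}

Let $\T^d=\R^d/\Z^d$, with Haar measure $\mathrm{d}x$. We write $\abs{\cdot}$ for the maximum norm on $\R^d$ and $\dist{\cdot}$ for the distance to the integer lattice. A frequency $\beta\in\T^d$ and a continuous map $A:\T^d\to M_m(\C)$ define a \emph{cocycle} $(\beta,A)$, with iterates
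\[
A_N(x)=A(x+(N-1)\beta)\cdots A(x),\qquad A_0=I .
\]
If $s_1\ge\dots\ge s_m$ denote singular values, its \emph{Lyapunov exponents} are
\begin{equation}
L_i(\beta,A)=\lim_{N\to\infty}\frac1N\int_{\T^d}\log s_i(A_N(x))\ud x\in[-\infty,\infty).
\end{equation}
We put $L=L_1$, so that $L_1+\dots+L_i=L(\beta,\Lambda^iA)$. Let $H_\beta$ be the closure of $\Z\beta$ in $\T^d$. The frequency is \emph{ergodic} if $H_\beta=\T^d$, that is, if $k\cdot\beta\notin\Z$ for all $k\in\Z^d\setminus\{0\}$.

Fix $0<\delta\le1$. Let $\An=\An(\T^d,M_m(\C))$ be the space of maps which extend holomorphically to a neighborhood of the strip $\{z\in\C^d/\Z^d:\abs{\im z}\le\delta\}$. The supremum of $\norm{A(z)}$ over this strip is denoted by $\norm{A}_\delta$, and the supremum over $\T^d$ by $\norm{A}_0$. The cocycle is \emph{singular} if $\det A$ has a zero on $\T^d$. We allow singular cocycles throughout, including those with $\det A\equiv0$.

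Jitomirskaya and Marx \cite{JM1} proved that $L(\beta,\cdot)$ is continuous on $\An$ when $d=1$, $m=2$ and $\beta$ is Diophantine. Our first result removes all three restrictions.

\begin{theorem}\label{thm_cont}
Let $d,m\ge1$ and $\beta\in\T^d$. If $A^{(j)}\to A$ in $\An$, and $\beta_j\to\beta$ with $\beta_j\in H_\beta$, then
\[
L_i(\beta_j,A^{(j)})\to L_i(\beta,A)\quad\text{in }[-\infty,\infty),\qquad 1\le i\le m .
\]
In particular, $L_i(\beta,\cdot)$ is continuous on $\An$ for every $\beta$, and $L_i$ is jointly continuous on $\T^d\times\An$ at every point whose frequency is ergodic.
\end{theorem}

The condition $\beta_j\in H_\beta$ is necessary (Remark \ref{rem_nec}). The quantitative form of Theorem \ref{thm_cont} involves the following functions.

\begin{definition}
For ergodic $\beta$, real $K\ge1$ and integer $n\ge0$, let
\begin{equation}\label{eq_W}
\Psi_\beta(K)=\max_{k\in\Z^d,\ 0<\abs{k}\le K}\frac1{\dist{k\cdot\beta}},\qquad
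W_\beta(n)=\sum_{j=0}^{n-1}\frac{\Psi_\beta(2^j)}{2^j}.
\end{equation}
For $0<\epsilon\le1$ let $\omega_\beta(\epsilon)=2^{-n}$, where $n\ge 0$ is the largest integer with $W_\beta(n)\le\log(1/\epsilon)$. Put $\omega_\beta(0)=0$, and $\omega_\beta(\epsilon)=1$ for $\epsilon>1$.
\end{definition}

By Dirichlet's principle $\Psi_\beta(K)\ge K$, so $W_\beta(n)\ge n$. Clearly $\omega_\beta(\epsilon)\to0$ as $\epsilon\to0$.

\begin{theorem}\label{thm_mod}
Let $\lambda\in\R$ and $S\ge1$. There are $C,c>0$, depending only on $d,m,\delta,\lambda,S$, such that for every ergodic $\beta$
\begin{equation}
\abs{L(\beta,A)-L(\beta,B)}\le C\,\omega_\beta\big(\norm{A-B}_0^{\,c}\big)
\end{equation}
whenever $\norm{A}_\delta,\norm{B}_\delta\le e^{\lambda+S}$ and $L(\beta,A),L(\beta,B)\ge\lambda$.
\end{theorem}

Applied to exterior powers, this covers the sums $L_1+\dots+L_i$ as well. Singular cocycles show that the estimate is sharp. For $s>0$, call $L(\beta,\cdot)$ \emph{locally $s$-log-H\"older} if every $A$ with $L(\beta,A)>-\infty$ has a neighborhood in $\An$ in which
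\[
\abs{L(\beta,B)-L(\beta,B')}\le C\big(\log(1/\norm{B-B'}_\delta)\big)^{-s}
\]
for some $C$. \emph{Locally H\"older} is understood in the same way. Let $U$ be the $2\times2$ matrix all of whose entries are $1$.

\begin{theorem}\label{thm_sharp}
\begin{itemize}
\item[(i)] Let $d=1$ and $A(x)=\diag(2-2\cos2\pi x,\,1)$. There are absolute constants $C,c>0$ such that, for every irrational $\beta$ and $0<\epsilon\le1/2$,
\[
L(\beta,A+\epsilon U)-L(\beta,A)\ge c\,\omega_\beta(\epsilon^C).
\]
\item[(ii)] Let $d\ge1$, $m\ge2$ and $\tau>1$. If $\beta$ is ergodic and $\dist{k\cdot\beta}\le\abs{k}^{-\tau}$ for infinitely many $k$, then $L(\beta,\cdot)$ is not locally $s$-log-H\"older for any $s>1/(\tau-1)$.
\end{itemize}
\end{theorem}

Let $\tau(\beta)\in[d,\infty]$ be the supremum of those $\tau$ for which $\dist{k\cdot\beta}\le\abs{k}^{-\tau}$ has infinitely many solutions. It equals $d$ for almost every $\beta$. For $d=1$, write $\beta=[0;a_1,a_2,\dots]$, with convergents $p_l/q_l$.

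\begin{coro}\label{coro_main}
Let $m\ge2$ and let $\beta$ be ergodic.
\begin{itemize}
\item[(i)] $L(\beta,\cdot)$ is locally $s$-log-H\"older for every $s<1/(\tau(\beta)-1)$ and for no $s>1/(\tau(\beta)-1)$. If $\tau>1$ and $\inf_{k\ne0}\abs{k}^\tau\dist{k\cdot\beta}>0$, then the exponent $s=1/(\tau-1)$ is admissible.
\item[(ii)] $L(\beta,\cdot)$ is locally H\"older if and only if $d=1$ and
\begin{equation}\label{eq_avg}
\sup_{l\ge1}\frac{a_1+\dots+a_l}{l}<\infty .
\end{equation}
\end{itemize}
\end{coro}

As in \cite{JM1}, one source of examples is the quasi-periodic Jacobi operator
\begin{equation}\label{eq_jacobi}
(H_x\psi)_n=c(x+n\beta)\psi_{n+1}+\overline{c}(x+(n-1)\beta)\psi_{n-1}+v(x+n\beta)\psi_n
\end{equation}
with $c$ analytic and $v$ real analytic. It is governed by the cocycle
\begin{equation}\label{eq_AE}
A^E(x)=\begin{pmatrix}E-v(x)&-\overline{c}(x-\beta)\\ c(x)&0\end{pmatrix},
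\end{equation}
which is singular when $c$ has zeros. Since our estimates need no gap, they hold at all energies, critical ones included. For instance, they give H\"older continuity of the Lyapunov exponent and of the integrated density of states of the critical almost Mathieu operator at every frequency of bounded type.

We now describe what was known. For $d=1$, Bourgain and Jitomirskaya \cite{BJ} proved joint continuity at irrational frequencies for Schr\"odinger cocycles. Singular $2\times2$ cocycles were treated in \cite{JKS,JM1} for Diophantine frequencies and in \cite{JM2} for all irrational ones. Avila, Jitomirskaya and Sadel \cite{AJS} then proved Theorem \ref{thm_cont} for $d=1$, irrational $\beta$ and all $m$. Their proof rests on dominated splittings of the complexified cocycle, which need not exist when $d\ge2$ \cite{DK3}.

For $d\ge2$, Bourgain \cite{B} treated Schr\"odinger cocycles at all frequencies. Powell \cite{P1} extended this to $m=2$ under the hypothesis $\det A\not\equiv0$. Duarte and Klein \cite{DK1,DK2} allowed all $m$ and arbitrary singularities, for a fixed Diophantine frequency. To our knowledge, for $d\ge 2$ Theorem \ref{thm_cont} was open when $m\ge3$, and when $\det A\equiv0$, apart from that fixed Diophantine case. Some strong regularity of $A$ is indispensable, since continuity fails in $C^\infty$ \cite{JM2,WY}.

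Moduli of continuity have mostly been studied under a gap condition such as $L_1>L_2$. In that case one has H\"older ($d=1$) or weak H\"older ($d\ge2$) estimates for Diophantine frequencies; see Goldstein and Schlag \cite{GS}, and \cite{DK1,DK2,P2}. Almost reducibility gives H\"older estimates for small or subcritical potentials; see \cite{AJ}, and the introduction of \cite{YY} for the present state of the non-critical theory. Arithmetic obstructions to H\"older continuity for the almost Mathieu operator were found in \cite{ALSZ}. Theorem \ref{thm_mod} does not replace these finer results in their own regimes. It determines what holds for all cocycles, with no gap and no information on the regime.

The key to the upper bounds is a uniform estimate for the growth of the iterates, Theorem \ref{thm_growth}. For $d=1$ it reads
\begin{equation}\label{eq_DK}
\log\norm{A_N(x)}\le N L(\beta,A)+C\Big(\frac{N}{q_l}+a_1+\dots+a_l\Big)\qquad\text{for all }x,\ N,\ l\ge1,
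\end{equation}
where $C$ depends only on $m$, $\delta$ and an upper bound for $e^{-L(\beta,A)}\norm{A}_\delta$. This is a one-sided matrix analogue of the classical bound for Birkhoff sums that follows from the Denjoy--Koksma inequality. Its counterparts for the joint spectral radius are the uniform product bounds of \cite{EW,CS}.

The proof uses neither large deviations nor domination. We arrange the weighted iterates in an infinite block matrix of rank at most $m$, and we bound its minors by a discrete maximum principle in two variables, the time and the order of the minor. The algebraic input is a determinant inequality which may be viewed as a three-matrix form of the avalanche principle of \cite{GS,DK1}. The analytic input is the sub-mean value inequality, together with convexity in the imaginary direction, a tool also central in \cite{AJS}.

The paper is organized as follows. Section \ref{sec_return} contains the arithmetic preparations. The uniform growth bound is proved in Section \ref{sec_growth}, and Theorems \ref{thm_cont} and \ref{thm_mod} are deduced from it in Section \ref{sec_cont}. Section \ref{sec_sharp} proves Theorem \ref{thm_sharp} and Corollary \ref{coro_main}. Section \ref{sec_rem} returns to Jacobi operators.

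\section{Summability of return distances} \label{sec_return}

In this section $\beta$ is ergodic, and we drop it from the notation $\Psi_\beta$, $W_\beta$. The best return of the orbit at time scale $2^j$ is
\[
r_j=\min\{\dist{p\beta}:\ p\in\Z,\ 2^j\le p\le2^{j+1}\}>0 .
\]
We show that these numbers are summable for every ergodic $\beta$, with a tail controlled by $\Psi$. We use the following case of the quantitative Kronecker theorem.

\begin{theorem}[{\cite[Ch.~V, Theorem XVII]{Ca}}]\label{thm_kron}
There is $\gamma=\gamma(d)\in(0,1)$ with the following property. Let $\theta\in\R^d$, $X>1$ and $r>0$. If
\[
\dist{k\cdot\theta}\le\gamma\max\{X\dist{k\cdot\beta},\,r\abs{k}\}\quad\text{for all }k\in\Z^d,
\]
then $\dist{a\beta-\theta}\le r$ for some integer $a$ with $\abs{a}\le X$.
\end{theorem}

\begin{prop}\label{prop_sum}
There is $C_d\ge1$, depending only on $d$, such that for all $K\ge1$
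\[
\sum_{j:\ 2^j\ge C_d\Psi(K)}r_j\le\frac{C_d}{K}.
\]
\end{prop}

\begin{proof}
Let $j\ge2$, and take $X=2^{j-1}$, $\theta=-3X\beta$, $r=r_j/2$. By the definition of $r_j$, the conclusion of Theorem \ref{thm_kron} fails. So there is $k\in\Z^d$ with
\[
\gamma\max\{X\dist{k\cdot\beta},\,r_j\abs{k}/2\}<\dist{k\cdot\theta}\le\min\{1/2,\,3X\dist{k\cdot\beta}\}.
\]
Then $k\neq0$, and
\[
\dist{k\cdot\beta}<\frac{2^{-j}}{\gamma},\qquad r_j\le\frac3\gamma\cdot\frac{2^j\dist{k\cdot\beta}}{\abs{k}} .
\]
For $i\in\Z$ let $K_i$ be the least $\abs{k}$ with $2^{-i-1}<\dist{k\cdot\beta}\le2^{-i}$, and $K_i=\infty$ if there is no such $k$. Fix an integer $s=s(d)\ge0$ with $2^s\ge1/\gamma$. We have shown that $r_j\le(3/\gamma)\sum_{i\ge j-s}2^{j-i}/K_i$. Hence, for $j_0\ge2$,
\[
\sum_{j\ge j_0}r_j\le\frac{3\cdot2^{s+1}}{\gamma}\sum_{i\ge j_0-s}\frac1{K_i}.
\]
It therefore suffices to prove that
\begin{equation}\label{eq_Ki}
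\sum_{i\ge i_0}\frac1{K_i}\le\frac{C(d)}{K}\qquad\text{if }2^{i_0}\ge2\Psi(K).
\end{equation}

For $i\ge i_0$ we have $K_i>K$, by the definition of $\Psi$. Let $l\ge1$, and let $i_0\le i_1<\dots<i_R$ be indices of equal parity with $K_{i_\nu}\le2^lK$. Let $k_\nu$ attain $K_{i_\nu}$, and choose $\xi_\nu\equiv k_\nu\cdot\beta \pmod 1$ with $\abs{\xi_\nu}=\dist{k_\nu\cdot\beta}$. Since $\sum_{\mu>\nu}\abs{\xi_\mu}\le2^{-i_\nu}/3<\abs{\xi_\nu}$, every nonzero $\varepsilon\in\{0,\pm1\}^R$ satisfies
\[
0<\Big|\sum_\nu\varepsilon_\nu\xi_\nu\Big|\le\frac43\,2^{-i_0}<\frac1{\Psi(K)}\le\frac12 .
\]
Consequently $\abs{\sum_\nu\varepsilon_\nu k_\nu}>K$. Thus the $2^R$ subset sums of $k_1,\dots,k_R$ are more than $K$ apart, and they lie in the cube $\abs{k}\le R2^lK$. Comparing volumes gives $2^R\le(2^{l+1}R+1)^d$, so $R\le C(d)\,l$. It follows that at most $2C(d)\,l$ indices $i\ge i_0$ have $2^{l-1}K<K_i\le2^lK$. Summing over $l$ proves \eqref{eq_Ki}.
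\end{proof}

Summability allows us to build the barrier for the maximum principle. It is a function of small slope whose concavity at time $t$ exceeds the error caused by a return of the orbit.

\begin{lemma}\label{lem_barrier}
There is $C=C(d,m)\ge2$ with the following property. For $\sigma\ge1$ and $0<\kappa\le2\sigma$ there are a number $T$ with
\[
5m^2/\kappa\le T\le C\,\Psi(C\sigma/\kappa)
\]
and a nondecreasing function $w$ on $[0,\infty)$ such that:
\begin{itemize}
\item[(i)] $\kappa t/4\le w(t)-2\kappa T\le\kappa t/2$ for all $t\ge0$;
\item[(ii)] for every $t>T$ there is an integer $p$ with $1\le p\le t/(16m^2)$, $\sigma\dist{p\beta}\le\kappa/(512m^2)$, and
\[
2w(t)-w(t+p)-w(t-p)>10+128\,m\sigma t\dist{p\beta}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Put
\[
P=16m^2,\qquad b=10^4mP^2,\qquad t_j=2^{j+1}P,\qquad c_j=b\,(2^{-j}+\sigma r_j).
\]
Let $K=4b(2+C_d)\sigma/\kappa\ge1$, and let $j_0$ be the least integer with $2^{j_0}\ge C_d\Psi(K)$. Then $2^{j_0}\ge K$, and Proposition \ref{prop_sum} gives
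\begin{equation}\label{eq_cj}
\sum_{j\ge j_0}c_j\le\frac{b\,(2+\sigma C_d)}{K}\le\frac\kappa4 .
\end{equation}
The number $T=t_{j_0}$ satisfies $2PK\le T\le4PC_d\Psi(K)$, so it lies in the required range. Define
\[
w(t)=2\kappa T+\frac{\kappa t}4+\sum_{j\ge j_0}c_jt_j\big(1-e^{-t/t_j}\big).
\]
Every term is nondecreasing and concave, and (i) follows from \eqref{eq_cj}.

Given $t>T$, take $j\ge j_0$ with $t_j\le t<2t_j$, and let $p\in[2^j,2^{j+1}]$ attain $r_j$. Then $1/(2P)\le p/t_j\le1/P$, so $p\le t/P$. By \eqref{eq_cj}, $\sigma r_j\le\kappa/(4b)\le\kappa/(512m^2)$. Keeping only the $j$th term of $w$, we get
\[
2w(t)-w(t+p)-w(t-p)\ge c_jt_je^{-t/t_j}\Big(\frac{p}{t_j}\Big)^2\ge\frac{c_jt}{8e^2P^2}\ge128\,m\,t\,(2^{-j}+\sigma r_j).
\]
Since $2^{-j}t\ge1$, this proves (ii).
\end{proof}

We end the section by computing $W$ for $d=1$. Recall that $q_0=1$, $q_{i+2}\ge2q_i$, and $a_{i+1}\le q_{i+1}/q_i\le2a_{i+1}$. The numbers $\theta_i=\abs{q_i\beta-p_i}$ satisfy
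\begin{equation}\label{eq_cf}
\frac1{2q_{i+1}}<\theta_i<\frac1{q_{i+1}},\qquad\dist{k\beta}\ge\theta_i\quad\text{for }0<\abs{k}<q_{i+1}.
\end{equation}

\begin{lemma}\label{lem_cf}
Let $d=1$, $n,l\ge0$, and $Z_l=\sum_{i=0}^lq_{i+1}/q_i$. If $2^n<q_{l+1}$, then $W(n+1)\le4Z_l$. If $2^n\ge q_l$, then $W(n+1)\ge Z_l/4$. Moreover, $W(n)=O(n)$ if and only if \eqref{eq_avg} holds.
\end{lemma}

\begin{proof}
By \eqref{eq_cf}, the terms of \eqref{eq_W} with $q_i\le2^j<q_{i+1}$ add up to at most $4q_{i+1}/q_i$. This gives the upper bound. The term with $j=\lceil\log_2q_i\rceil$ is at least $q_{i+1}/(2q_i)$, and each $j$ arises from at most two values of $i$. This gives the lower bound.

If $q_l\le2^n<q_{l+1}$, then $l\le2n+1$. So \eqref{eq_avg} implies $W(n)=O(n)$. Conversely, if $W(n)=O(n)$, the lower bound with $n=\lceil\log_2q_l\rceil$ gives
\[
\sum_{i=1}^{l}a_i\le C(1+\log q_l)\le C+C\sum_{i=1}^l\log(1+a_i)\le\frac12\sum_{i=1}^la_i+C'l ,
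\]
which is \eqref{eq_avg}.
\end{proof}

\section{Uniform growth bound} \label{sec_growth}

\begin{theorem}[Uniform growth bound]\label{thm_growth}
There is $C=C(d,m)$ with the following property. Let $\beta$ be ergodic and $A\in\An$. Let $\lambda\in\R$ and $S\ge1$ satisfy $L(\beta,A)\le\lambda$ and $\norm{A}_\delta\le e^{\lambda+S}$. Then for all integers $n,N\ge0$ and all $x\in\T^d$,
\begin{equation}\label{eq_growth}
\log\norm{A_N(x)}\le N\lambda+\frac{CS}{\delta}\big(2^{-n}N+W_\beta(n)\big).
\end{equation}
\end{theorem}

For $d=1$, choose the least $n\ge0$ with $2^n\ge q_l$ and apply Lemma \ref{lem_cf}; this gives \eqref{eq_DK}.

Replacing $A$ by $e^{-\lambda}A$, we assume for the rest of the section that $\lambda=0$. Put $\sigma=S/\delta\ge1$.

By the three lines theorem, $y\mapsto\sup_{x\in\T^d}\log\norm{F(x+\ii y)}$ is convex for every $F$ that is holomorphic and periodic on a strip. We also use Furman's theorem \cite[Theorem 1]{F}: a continuous subadditive sequence $(f_N)$ over a uniquely ergodic system satisfies $\limsup\frac1N\sup f_N\le\lim\frac1N\int f_N$. Apply it to $f_N=\log^+\norm{A_N}$, for which the right side is $\max\{L(\beta,A),0\}=0$. Then interpolate between the real torus and the boundary of the strip. We find, for each $\eta>0$, a constant $C_\eta$ such that
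\begin{equation}\label{eq_soft}
\norm{A_N(x+\ii y)}\le C_\eta\,e^{N(\eta+\sigma\abs{y})},\qquad\abs{y}\le\delta .
\end{equation}
This constant depends on $A$ and $\beta$ in an uncontrolled way. It will only serve to show that certain suprema are finite or attained.

For $0<\kappa\le2S$ define
\[
\Phi(\kappa)=\sup\Big\{\log\norm{A_N(z)}-\kappa N:\ N\ge0,\ \abs{\im z}\le\frac{\kappa}{8\sigma}\Big\}.
\]
Note that $\kappa/(8\sigma)\le\delta/4$. By \eqref{eq_soft}, $0\le\Phi(\kappa)<\infty$. Also $\Phi(\kappa)=0$ for $\kappa\ge S$. The heart of the paper is the following estimate for the cost of halving $\kappa$.

\begin{prop}\label{prop_half}
There is $C_1=C_1(d,m)\ge2$ such that for $0<\kappa\le2S$
\[
\Phi(\kappa/2)\le\Phi(\kappa)+C_1\kappa\,\Psi_\beta(C_1\sigma/\kappa).
\]
\end{prop}

For a finite or infinite matrix $X$, let $\Delta^l(X)$ be the supremum of the absolute values of its $l\times l$ minors, with $\Delta^0(X)=1$.

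\begin{lemma}\label{lem_det}
If $X=\left(\begin{smallmatrix}X_{11}&X_{12}\\X_{21}&X_{22}\end{smallmatrix}\right)$ consists of four $k\times k$ blocks, then
\[
\abs{\det X_{11}\det X_{22}-\det X_{12}\det X_{21}}\le16^k\,\Delta^{k-1}(X)\,\Delta^{k+1}(X).
\]
\end{lemma}

\begin{proof}
The left side is the absolute value of a $2\times2$ minor of $\Lambda^kX$. So it is at most the product of the two largest singular values of $\Lambda^kX$. In terms of the singular values $s_i$ of $X$, this product is
\[
(s_1\cdots s_k)(s_1\cdots s_{k-1}s_{k+1})=\norm{\Lambda^{k-1}X}\,\norm{\Lambda^{k+1}X}.
\]
Finally, $\norm{\Lambda^lX}\le\binom{2k}{l}\Delta^l(X)\le4^k\Delta^l(X)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_half}]
Put $h=\kappa/(8\sigma)$ and $\Gamma=\Phi(\kappa)+\log m$. Let $T$ and $w$ be given by Lemma \ref{lem_barrier}, which applies because $\kappa\le2S\le2\sigma$.

\smallskip
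\emph{Step 1: a matrix of iterates.}
For an integer $t\ge0$ and $\abs{\im z}\le h$, let $G_t(z)$ be the infinite block matrix whose $m\times m$ block in position $(i,j)$, $i,j\ge0$, is
\[
e^{-\kappa(i+j)}A_{i+t+j}(z-j\beta)=\big[e^{-\kappa i}A_i(z+t\beta)\big]\,A_t(z)\,\big[e^{-\kappa j}A_j(z-j\beta)\big].
\]
The factorization shows that $G_t(z)$ has rank at most $m$. Its entries are bounded by $e^{\Phi(\kappa)+\kappa t}$.

Let $I$ be a list of $k\le m$ row indices and $J$ a list of $k$ column indices. Write $G^{I,J}$ for the corresponding submatrix of $G$, and $I+p$ for the list obtained by moving each index of $I$ forward by $p$ blocks. Put $D_t(z)=\det G_t^{I,J}(z)$, a holomorphic function of $z$. For $1\le p\le t$ and $G=G_{t-p}(z+p\beta)$, the definition gives
\begin{align*}
G^{I,J}&=G^{I,J}_{t-p}(z+p\beta),& G^{I,J+p}&=e^{-\kappa p}\,G^{I,J}_t(z),\\
G^{I+p,J}&=e^{-\kappa p}\,G^{I,J}_t(z+p\beta),& G^{I+p,J+p}&=e^{-2\kappa p}\,G^{I,J}_{t+p}(z).
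\end{align*}
Apply Lemma \ref{lem_det} to the matrix formed by these four blocks. Each of its minors is zero or, up to sign, a minor of $G$. Therefore
\begin{equation}\label{eq_three}
\abs{D_t(z)D_t(z+p\beta)}\le\abs{D_{t+p}(z)D_{t-p}(z+p\beta)}+e^{3m+2m\kappa p}\,\Delta^{k-1}(G)\,\Delta^{k+1}(G).
\end{equation}
For $k=m$ the last term vanishes.

\smallskip
\emph{Step 2: the extremal minor.}
For $0\le l\le m$ and $\abs{y}\le h$ let
\[
M^l_t(y)=\sup_{x\in\T^d}\log\Delta^l\big(G_t(x+\ii y)\big)-l\,\Gamma .
\]
This is a convex function of $y$. Since $l!\le m^l$, the bound on the entries gives
\begin{equation}\label{eq_triv}
M^l_t(y)\le l\kappa t .
\end{equation}
Put $g_l=l-l^2/(2m)$. Then $l/2\le g_l\le l$ for $0\le l\le m$, and $g_{l-1}+g_{l+1}=2g_l-1/m$. Fix $y_0$ with $\abs{y_0}\le h/2$. We claim that
\begin{equation}\label{eq_claim}
M^l_t(y_0)\le g_l\,w(t)\qquad\text{for all }1\le l\le m,\ t\ge0 .
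\end{equation}

Suppose this fails. By \eqref{eq_soft} with $\eta=\kappa/32$, the entries of $G_t(x+\ii y_0)$ are at most $C_\eta e^{3\kappa t/32}$. Since $g_lw(t)\ge l\kappa t/8$, it follows that $M^l_t(y_0)-g_lw(t)\to-\infty$ as $t\to\infty$, for $1\le l\le m$. So this difference attains a positive maximum $\mathcal E$, at a pair which we call $(k,t)$ from now on. We have $t>T$, because $g_kw(t)\ge k\kappa T$ and \eqref{eq_triv} holds.

Let $p$ be given by Lemma \ref{lem_barrier}(ii) for this $t$. Put $r=\dist{p\beta}$, and note that $r\le h/2$. For all $0\le l\le m$ and $s\ge0$ we have $M^l_s(y_0)\le\mathcal E+g_lw(s)$, and the right side is positive. At distance $h/2$ from $y_0$ we have \eqref{eq_triv}. Since $2\kappa/h=16\sigma$, convexity gives
\begin{equation}\label{eq_upper}
M^l_s(y)\le\mathcal E+g_lw(s)+16\sigma lsr\qquad\text{for }\abs{y-y_0}\le r .
\end{equation}
Put
\[
Q=k\Gamma+\mathcal E+g_kw(t),\qquad\xi=16\sigma ktr .
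\]
By the choice of $(k,t)$, there are lists $I,J$ of length $k$ and a point $z_0=x_0+\ii y_0$ with $\log\abs{D_t(z_0)}\ge Q-1$.

\smallskip
\emph{Step 3: two nearly extremal points on one orbit.}
Choose $v\in\R^d$ with $v\equiv p\beta$ and $\abs{v}=r$. The function
\[
u(\zeta)=\log\abs{D_t(z_0+\zeta v)}-Q-\xi
\]
is subharmonic near the closed unit disc. By \eqref{eq_upper} it is nonpositive on that disc, and $u(0)\ge-1-\xi$. So its area integral over the disc is at least $-\pi(1+\xi)$. The discs $\abs{\zeta\pm1/2}<1/2$ are disjoint, lie in the unit disc, and have area $\pi/4$. Hence there is $\zeta$ with $\abs{\zeta+1/2}<1/2$ and
\[
u(\zeta)+u(\zeta+1)\ge-4(1+\xi).
\]
Put $z=z_0+\zeta v$. Then $z+p\beta=z_0+(\zeta+1)v$ in $\C^d/\Z^d$, and $\abs{\im z-y_0}\le r$. We obtain
\begin{equation}\label{eq_lower}
\log\abs{D_t(z)D_t(z+p\beta)}\ge2Q-4-2\xi .
\end{equation}

\smallskip
\emph{Step 4: the contradiction.}
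We bound the two terms on the right of \eqref{eq_three} by means of \eqref{eq_upper}. Note that $4\xi\le64m\sigma tr$.

The logarithm of the first term is at most
\[
2Q+2\xi-g_k\big(2w(t)-w(t+p)-w(t-p)\big).
\]
By Lemma \ref{lem_barrier}(ii) and $g_k\ge1/2$, this is at most $2Q-5-2\xi$.

The second term is zero if $k=m$. If $k<m$, then, as $w$ is nondecreasing, its logarithm is at most
\begin{multline*}
3m+2m\kappa p+2k\Gamma+2\mathcal E+(g_{k-1}+g_{k+1})w(t)+2\xi\\
=2Q+2\xi+3m+2m\kappa p-\frac{w(t)}m .
\end{multline*}
By Lemma \ref{lem_barrier} we have $2m\kappa p\le\kappa t/(8m)$ and $4\xi\le\kappa t/(8m)$, while
\[
\frac{w(t)}m\ge\frac{2\kappa T}m+\frac{\kappa t}{4m}\ge10m+\frac{\kappa t}{4m}.
\]
So this logarithm is also at most $2Q-5-2\xi$.

Thus \eqref{eq_three} gives $\log\abs{D_t(z)D_t(z+p\beta)}\le2Q-5-2\xi+\log2$. This contradicts \eqref{eq_lower}, and \eqref{eq_claim} is proved.

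\smallskip
Now use \eqref{eq_claim} with $l=1$. The block $(0,0)$ of $G_t(z)$ is $A_t(z)$. So for all $t\ge0$ and $\abs{\im z}\le h/2$,
\[
\log\norm{A_t(z)}\le\log m+\Gamma+w(t)\le\Phi(\kappa)+2\log m+2\kappa T+\kappa t/2 .
\]
That is, $\Phi(\kappa/2)\le\Phi(\kappa)+2\log m+2\kappa T$. The bounds on $T$ in Lemma \ref{lem_barrier} finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_growth}]
Let $\kappa_j=2^{-j}C_1\sigma$, so that $\kappa_0\ge S$. Let $j_1\ge0$ be the largest index with $\kappa_{j_1}\ge S$; then $\kappa_{j_1}<2S$ and $\Phi(\kappa_{j_1})=0$. If $n\le j_1$, then $\log\norm{A_N(x)}\le SN\le\kappa_nN$. If $n>j_1$, Proposition \ref{prop_half} gives
\[
\Phi(\kappa_n)\le\sum_{j=j_1}^{n-1}C_1\kappa_j\Psi_\beta(2^j)\le C_1^2\sigma W_\beta(n).
\]
In both cases \eqref{eq_growth} holds with $C=C_1^2$.
\end{proof}

\section{Continuity of the exponents} \label{sec_cont}

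\begin{proof}[Proof of Theorem \ref{thm_mod}]
Let $C$ be the constant of Theorem \ref{thm_growth}, and put $\sigma=S/\delta$, $c=1/(C\sigma+1)$ and $\epsilon=\norm{A-B}_0$. Both exponents lie in $[\lambda,\lambda+S]$, so we may assume $0<\epsilon\le1$. Define $n$ by $\omega_\beta(\epsilon^c)=2^{-n}$. Put
\[
\lambda'=L(\beta,A)\ge\lambda,\qquad\kappa=C\sigma2^{-n},\qquad F=C\sigma W_\beta(n).
\]
By the choice of $n$, we have $\epsilon e^F\le e^{-W_\beta(n)}\le2^{-n}$.

We use the standard adapted norms on $\C^m$,
\[
\norm{v}_{(x)}=\sup_{N\ge0}e^{-N(\lambda'+\kappa)}\norm{A_N(x)v}.
\]
Theorem \ref{thm_growth}, applied with $\lambda'$, gives $\norm{v}\le\norm{v}_{(x)}\le e^F\norm{v}$. By construction, $\norm{A(x)v}_{(x+\beta)}\le e^{\lambda'+\kappa}\norm{v}_{(x)}$. Hence
\[
\norm{B(x)v}_{(x+\beta)}\le\big(e^{\lambda'+\kappa}+\epsilon e^F\big)\norm{v}_{(x)} .
\]
Iterating, we get
\[
L(\beta,B)\le\lambda'+\kappa+e^{-\lambda}\epsilon e^F\le L(\beta,A)+(C\sigma+e^{-\lambda})2^{-n}.
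\]
The same holds with $A$ and $B$ exchanged.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_cont}]
It suffices to treat $L=L_1$, for all $m$. Indeed, this gives convergence of $L(\beta_j,\Lambda^iA^{(j)})$ for every $i$. If $L(\beta,\Lambda^iA)$ is finite, then so is $L(\beta,\Lambda^{i-1}A)$, and $L_i$ converges as a difference. Otherwise $L_i(\beta,A)=-\infty$, and $L_i(\beta_j,A^{(j)})\le L(\beta_j,\Lambda^iA^{(j)})/i\to-\infty$.

By subadditivity, $L(\beta,A)$ is the infimum over $N\ge1$ and $\eta>0$ of the continuous functions $N^{-1}\int\log(\norm{A_N}+\eta)\ud x$. So $L$ is upper semicontinuous on $\T^d\times\An$. We may therefore assume that $L(\beta,A)>-\infty$.

\smallskip
\emph{Case 1: $\beta$ is ergodic.}
If convergence fails, then along a subsequence $L(\beta_j,A^{(j)})<\lambda<L(\beta,A)$ for some real $\lambda$. The first inequality is an open condition on $\beta_j$, by upper semicontinuity. So after moving $\beta_j$ by less than $1/j$, we may assume that it is ergodic. Choose $S\ge1$ with $\norm{A^{(j)}}_\delta\le e^{\lambda+S}$ for all $j$, and apply Theorem \ref{thm_growth} to $(\beta_j,A^{(j)})$.

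For fixed $n$, the quantity $W_\beta(n)$ involves only finitely many small divisors, so $W_{\beta_j}(n)\to W_\beta(n)$. Letting $j\to\infty$ with $n,N,x$ fixed, we see that \eqref{eq_growth} holds for $(\beta,A)$. Hence $L(\beta,A)\le\lambda+2^{-n}CS/\delta$ for every $n$. This is a contradiction.

\smallskip
\emph{Case 2: $\beta$ is arbitrary.}
Let $H^0$ be the identity component of $H_\beta$, and $q$ its index in $H_\beta$. There is an isomorphism $\iota:\T^{d'}\to H^0$, $0\le d'\le d$, given by an integer matrix. Write $q\beta=\iota(\beta')$ and $q\beta_j=\iota(\beta_j')$. Then $\beta_j'\to\beta'$. The closure of $\Z q\beta$ lies in $H^0$ and has index at most $q$ in $H_\beta$, so it equals $H^0$. Thus $\beta'$ is ergodic on $\T^{d'}$.

For $\abs{\im z}<\delta/2$ define
\[
\ell_j(z)=L\big(\beta_j',\,A^{(j)}_q(z+\iota(\cdot))\big),\qquad\ell(z)=L\big(\beta',\,A_q(z+\iota(\cdot))\big),
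\]
where $A^{(j)}$ is iterated over $\beta_j$. The cocycles on $\T^{d'}$ which appear here converge uniformly on a fixed strip. So $\ell_j(z)\to\ell(z)$ for every $z$, by Case 1. (If $d'=0$, this is continuity of the spectral radius.)

The function $\ell_j$ is the decreasing limit, along $N=2^i$, of
\[
\frac1N\int_{\T^{d'}}\log\norm{A^{(j)}_{qN}(z+\iota(u))}\ud u .
\]
So it is plurisubharmonic or identically $-\infty$, and it is bounded above uniformly in $j$. The same description applies to $\ell$. Put $\mu_j(y)=\int_{\T^d}\ell_j(x+\ii y)\ud x$, and define $\mu$ in the same way from $\ell$. By Fubini's theorem and monotone convergence,
\[
\mu_j(0)=qL(\beta_j,A^{(j)}),\qquad\mu(0)=qL(\beta,A)>-\infty .
\]
In particular $\ell\not\equiv-\infty$. On a connected open set, a sequence of subharmonic functions which is bounded above and does not tend to $-\infty$ locally uniformly has a subsequence converging in $L^1_{\mathrm{loc}}$ \cite[Theorem 4.1.9]{H}. Applying this to subsequences of $(\ell_j)$, we get $\ell_j\to\ell$ in $L^1_{\mathrm{loc}}$. Hence $\mu_j\to\mu$ in $L^1_{\mathrm{loc}}$. The functions $\mu_j$ and $\mu$ are convex, being plurisubharmonic functions of $\im z$ alone. So the convergence is locally uniform, and $\mu_j(0)\to\mu(0)$.
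\end{proof}

\begin{remark}\label{rem_nec}
Suppose that $\beta_j\notin H_\beta$ for infinitely many $j$. The group of $k\in\Z^d$ with $k\cdot\beta\in\Z$ is finitely generated, so one such $k$ has $k\cdot\beta_j\notin\Z$ for infinitely many $j$. For $A(x)=\diag(e^{\cos2\pi k\cdot x},1)$ we have $L(\beta_j,A)=0$ for these $j$, while $L(\beta,A)=1/\pi$. This is a variant of a well-known example; see \cite{P1}. Thus, for $m\ge2$, Theorem \ref{thm_cont} describes exactly those sequences $\beta_j\to\beta$ along which the exponents of all analytic cocycles converge.
\end{remark}

\section{Optimality of the modulus} \label{sec_sharp}

Write $\mathbf e(t)=e^{2\pi\ii t}$. Let $\beta$ be ergodic, and let $f\ge0$ be a trigonometric polynomial on $\T^d$ with $\int\log f=0$. Put $f_N(x)=\prod_{j=0}^{N-1}f(x+j\beta)$. Both exponents of $A=\diag(f,1)$ vanish. The perturbation $\epsilon U$ allows an orbit to switch between the two coordinate directions, and so to profit from the fluctuations of $f_N$.

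Precisely, let $b_M(x)$ be the $(2,2)$ entry of the $M$th iterate of $A+\epsilon U$. All entries are nonnegative, so $b_{M+M'}(x)\ge b_{M'}(x+M\beta)\,b_M(x)$. Therefore
\begin{equation}\label{eq_bM}
L(\beta,A+\epsilon U)\ge\frac1M\int\log b_M\ud x\qquad\text{for every }M\ge1 .
\end{equation}
Keeping a single term in the expansion of the matrix product, we find that
\begin{equation}\label{eq_path}
b_M(x)\ge(1+\epsilon)^M,\qquad b_M(x)\ge\epsilon^2f_N(x+j\beta)\quad\text{if }j\ge1,\ j+N<M .
\end{equation}

For part (i) of Theorem \ref{thm_sharp} we take $f(x)=2-2\cos2\pi x$. The function $\log f$ has mean zero and Fourier coefficients $-1/\abs{k}$, $k\ne0$. The growth of the products $f_N$ has been studied in much detail; see for instance \cite{L}. The following rough bound is enough for us. Put $R=200$ and
\[
\mathcal I=\{0\le i\le l:\ q_{i+1}/q_i\ge R\},\qquad\Sigma_l=\sum_{i\in\mathcal I}\frac{q_{i+1}}{q_i}.
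\]

\begin{lemma}\label{lem_riesz}
There is $0\le N<2q_{l+1}$ with $\max_x\log f_N(x)\ge\Sigma_l/25$.
\end{lemma}

\begin{proof}
For $k\ne0$ let $\gamma(k)=-\abs{k}^{-1}(1-\mathbf e(k\beta))^{-1}$. The $k$th Fourier coefficient of $\log f_N$ is $\gamma(k)(1-\mathbf e(Nk\beta))$, and
\[
\frac1{2\pi\abs{k}\dist{k\beta}}\le\abs{\gamma(k)}\le\frac1{4\abs{k}\dist{k\beta}} .
\]
If $i<i'$ belong to $\mathcal I$, then $q_{i'}\ge Rq_i$, and $\theta_{i'}\le2\theta_i/R$ by \eqref{eq_cf}. So the Riesz product
\[
V(x)=\prod_{i\in\mathcal I}\big(1+\cos(2\pi q_ix+\arg\gamma(q_i))\big)
\]
is a probability density. Its nonzero frequencies are the distinct numbers $\sum_{i\in\mathcal J}\pm q_i$ with $\emptyset\ne\mathcal J\subset\mathcal I$, and the corresponding coefficients have modulus $2^{-\#\mathcal J}$. We compute $\int V\log f_N$ by Parseval's formula.

The frequencies $\pm q_i$ contribute $\abs{\gamma(q_i)}(1-\cos2\pi Nq_i\beta)$, and $\abs{\gamma(q_i)}\ge q_{i+1}/(2\pi q_i)$. The mean of $\cos2\pi Nq_i\beta$ over $0\le N<2q_{l+1}$ has modulus at most $1/(4q_{l+1}\theta_i)\le1/2$. So for some $N$ in this range, these frequencies contribute at least $\Sigma_l/(4\pi)$ in total.

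Now let $\mathcal J$ have least element $i$ and largest element $i'>i$, and let $s$ be the number of elements of $\mathcal I$ strictly between them. The corresponding frequencies $k$ satisfy $\abs{k}\ge q_{i'}/2$ and $\dist{k\beta}\ge\theta_i/2$. Hence $\abs{\gamma(k)}\le2q_{i+1}/q_{i'}\le2R^{-s}$. There are $2^s$ sets $\mathcal J$ for given $i,i'$. So all remaining frequencies together contribute, in modulus, at most
\[
4\,\#\mathcal I\sum_{s\ge0}(2/R)^s\le\frac{6\Sigma_l}R .
\]
Since $1/(4\pi)-6/R>1/25$, we get $\int V\log f_N\ge\Sigma_l/25$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_sharp}(i)]
Let $C=600+16R$ and $t=\log(1/\epsilon)\ge\log2$. Define $n$ by $\omega_\beta(\epsilon^C)=2^{-n}$, and $l$ by $q_l\le2^n<q_{l+1}$. Then $l\le2n+1$, and Lemma \ref{lem_cf} gives
\[
Ct<W_\beta(n+1)\le4\Sigma_l+8R(n+1).
\]

Suppose first that $\Sigma_l<150t$. Then $t<(n+1)/2$, so $\epsilon>2^{-n-1}$. By \eqref{eq_bM} and \eqref{eq_path}, $L(\beta,A+\epsilon U)\ge\log(1+\epsilon)\ge2^{-n}/4$.

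Suppose now that $\Sigma_l\ge150t$. Then $\Sigma_l>0$, so $\Sigma_l\ge R$. It follows that $\Sigma_l\ge q_{l+1}/q_l$, whether or not $l\in\mathcal I$. Take $N$ from Lemma \ref{lem_riesz}. The function $f_N$ is a trigonometric polynomial of degree less than $2q_{l+1}$. By Bernstein's inequality, $f_N\ge\frac12e^{\Sigma_l/25}$ on an interval $Y$ of length $1/(4\pi q_{l+1})$. By \eqref{eq_cf}, the intervals $Y-j\beta$, $1\le j\le q_{l+1}$, are disjoint, so their union has measure $1/(4\pi)$. Take $M=3q_{l+1}$. On this union, \eqref{eq_path} gives
\[
\log b_M\ge\Sigma_l/25-\log2-2t\ge\Sigma_l/50,
\]
and $\log b_M\ge0$ elsewhere. By \eqref{eq_bM},
\[
L(\beta,A+\epsilon U)\ge\frac{\Sigma_l}{600\pi q_{l+1}}\ge\frac1{600\pi q_l}\ge\frac{2^{-n}}{600\pi}.\qedhere
\]
\end{proof}

In higher dimension we need $\log f$ to have a Fourier coefficient of size almost $1/\abs{k}$ at a prescribed $k$. We achieve this by making the zero set of $f$ very flat in the directions orthogonal to $k$.

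\begin{lemma}\label{lem_flat}
Let $\eta>0$. There are an integer $n_0\ge1$, a constant $c>0$, and a compact set $\mathcal F$ of nonconstant real trigonometric polynomials on $\T^d$ of bounded degree, with the following property. For all sufficiently large $k\in n_0\Z^d$ there is $\phi\in\mathcal F$ with
\[
\Big|\int_{\T^d}\log\abs{\phi(x)}\,\mathbf e(-k\cdot x)\ud x\Big|\ge c\,\abs{k}^{-1-\eta}.
\]
\end{lemma}

\begin{proof}
Choose $\nu\ge1$ with $d/(2\nu+1)\le\eta$. Let $\psi$ be the trigonometric polynomial of degree $\nu$ with $\psi(0)=0$ and $\psi'(t)=1-c_\nu\sin^{2\nu}\pi t$, where $c_\nu$ is chosen so that $\psi'$ has mean zero. The phase $\psi(t)-t$ has only one critical point modulo $1$, at $t=0$, and there it vanishes to order exactly $2\nu+1$. By the method of stationary phase \cite[Ch.~VIII, \S1.3]{St},
\[
\abs{n}^{1/(2\nu+1)}\int_\T\mathbf e\big(n(\psi(t)-t)\big)\ud t
\]
tends to a nonzero limit as the integer $n$ tends to $\pm\infty$. (In the model case, $\int_\R\exp(\pm\ii t^{2\nu+1})\ud t=2\,\Gamma\big(1+\frac1{2\nu+1}\big)\cos\frac{\pi}{4\nu+2}\ne0$.) Choose $n_0$ so that this expression is bounded away from zero for $\abs{n}\ge n_0$.

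For $k\in n_0\Z^d\setminus\{0\}$ put $v(x)=\abs{k}^{-1}\sum_ik_i\psi(x_i)$. The following integral factors into $d$ one-dimensional ones, and we get
\begin{equation}\label{eq_osc}
\Big|\int_{\T^d}\mathbf e\big(\abs{k}v(x)-k\cdot x\big)\ud x\Big|\ge c\,\abs{k}^{-\eta}.
\end{equation}
Let $\rho=d\max\abs{\psi}$, so that $\abs{v}\le\rho$. For $u\in\R$ let
\[
F(u)=\int_{\T^d}\log\abs{v(x)-u}\,\mathbf e(-k\cdot x)\ud x .
\]
We have $\int v^j\,\mathbf e(-k\cdot x)\ud x=0$ for $0\le j<\abs{k}/\nu$. Expanding the logarithm, we get $\abs{F(u)}\le2(\rho/\abs{u})^{\abs{k}/\nu}$ for $\abs{u}\ge2\rho$. So for large $k$, the function $F$ is integrable on $\R$, and $\int_{\abs{u}\ge2\rho}\abs{F}$ is exponentially small in $\abs{k}$.

Now $F$ is the convolution of $\log\abs{\cdot}$ with the image of the measure $\mathbf e(-k\cdot x)\ud x$ under $v$. Away from the origin, the Fourier transform of $\log\abs{\cdot}$ is $-1/(2\abs{\cdot})$. Hence
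\[
\int_\R F(u)\,\mathbf e(\abs{k}u)\ud u=-\frac1{2\abs{k}}\int_{\T^d}\mathbf e\big(\abs{k}v(x)-k\cdot x\big)\ud x .
\]
By \eqref{eq_osc}, there is $u\in[-2\rho,2\rho]$ with $\abs{F(u)}\ge c'\abs{k}^{-1-\eta}$. So we may take for $\mathcal F$ the set of all $\sum_i\alpha_i\psi(x_i)-u$ with $\abs{\alpha}=1$ and $\abs{u}\le2\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_sharp}(ii)]
We may assume $m=2$, since a zero block can be added. Let $s>1/(\tau-1)$, and choose $\eta>0$ with $s(\tau-1-\eta)>1+\eta$. Below, $c_1,c_2,\ldots$ are positive and independent of $k$.

Multiplying the given vectors by $n_0$, we obtain infinitely many $k\in n_0\Z^d$ with $\dist{k\cdot\beta}\le\abs{k}^{-\tau}/(2c_1)$. For each large one, take $\phi$ from Lemma \ref{lem_flat}, and put
\[
f=\phi^2\exp\Big(-\int\log\phi^2\Big),\qquad A^{(k)}=\diag(f,1).
\]
Along a subsequence, $\phi$ converges in $\mathcal F$. The integrals $\int\log\phi^2$ then converge to a finite limit, by Theorem \ref{thm_cont} with $m=1$. So $A^{(k)}$ converges in $\An$ to a cocycle $A$ with $L(\beta,A)=0$.

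Let $N=\lfloor c_1\abs{k}^\tau\rfloor$. Then $N\dist{k\cdot\beta}\le1/2$, so $\abs{\sum_{j<N}\mathbf e(jk\cdot\beta)}\ge2N/\pi$. Hence the $k$th Fourier coefficient of $\log f_N$ has modulus at least $2c_2N\abs{k}^{-1-\eta}$. Since $\log f_N$ has mean zero,
\[
\int\log^+f_N=\frac12\int\abs{\log f_N}\ge c_2N\abs{k}^{-1-\eta}.
\]
Define $\epsilon$ by $\log(1/\epsilon)=c_2N\abs{k}^{-1-\eta}/4$. This quantity is comparable to $\abs{k}^{\tau-1-\eta}$, so $\epsilon\to0$. By \eqref{eq_path},
\[
\log b_{N+2}(x)\ge\log^+f_N(x+\beta)-2\log(1/\epsilon).
\]
Thus \eqref{eq_bM} gives
\[
L(\beta,A^{(k)}+\epsilon U)-L(\beta,A^{(k)})\ge c_3\abs{k}^{-1-\eta}.
\]
By the choice of $\eta$, the right side is not $O\big((\log1/\epsilon)^{-s}\big)$. Both cocycles tend to $A$, and their distance is $2\epsilon$. So the $s$-log-H\"older estimate fails in every neighborhood of $A$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro_main}]
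By Theorem \ref{thm_cont}, every $A$ with $L(\beta,A)>-\infty$ has a neighborhood to which Theorem \ref{thm_mod} applies.

If $\Psi_\beta(K)=O(K^\tau)$ with $\tau>1$, then $W_\beta(n)=O(2^{n(\tau-1)})$, and therefore $\omega_\beta(\epsilon)=O\big((\log1/\epsilon)^{-1/(\tau-1)}\big)$. This applies to every $\tau>\tau(\beta)$. Together with Theorem \ref{thm_sharp}(ii), it proves (i).

If $d\ge2$, then $\tau(\beta)\ge2$, and (i) excludes H\"older continuity. Let $d=1$. By Theorems \ref{thm_mod} and \ref{thm_sharp}(i), $L(\beta,\cdot)$ is locally H\"older if and only if $\omega_\beta(\epsilon)=O(\epsilon^\gamma)$ for some $\gamma>0$. By the definition of $\omega_\beta$, this means that $W_\beta(n)=O(n)$. Lemma \ref{lem_cf} finishes the proof.
\end{proof}

\section{Concluding remarks} \label{sec_rem}

The paper \cite{JM1} also considers the exponent of the normalized cocycle $\abs{\det A}^{-1/2}A$, for $m=2$ and $\det A\not\equiv0$. It equals $L(\beta,A)-\frac12L(\beta,\det A)$, so Theorems \ref{thm_cont} and \ref{thm_mod} apply to it. For the cocycle \eqref{eq_AE} it is the Lyapunov exponent of the Jacobi operator, and we obtain the following.

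\begin{coro}
Let $d\geq1$ and $c\not\equiv0$. The Lyapunov exponent of \eqref{eq_jacobi} is continuous in $(E,v,c)$ for every $\beta$, and jointly continuous in $(\beta,E,v,c)$ at ergodic $\beta$. For ergodic $\beta$ it has, locally in $(E,v,c)$, a modulus of continuity of the form $C\omega_\beta(\epsilon^\gamma)$ with $\gamma>0$.
\end{coro}

In particular, under \eqref{eq_avg} the Lyapunov exponent of the extended Harper's model considered in \cite{JM1} is locally H\"older in the energy and in the nonzero coupling vector, across all of its phase transitions.

For Schr\"odinger operators ($c\equiv1$), let $\mathcal N$ be the density of states measure. The Thouless formula $L(\beta,A^E)=\int\log\abs{E-E'}\ud\mathcal N(E')$, valid for complex $E$, gives for real $E$
\[
\mathcal N([E-\epsilon,E+\epsilon])\le\frac2{\log2}\big(L(\beta,A^{E+\ii\epsilon})-L(\beta,A^E)\big).
\]
We combine this with Theorem \ref{thm_mod}, and we use Theorem \ref{thm_growth} with $n=\lceil\log_2N\rceil$.

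\begin{coro}
Let $d=1$, $c\equiv1$, let $v$ be real analytic, and let $\beta$ satisfy \eqref{eq_avg}. Then the integrated density of states is H\"older continuous. Moreover, there is $C$ such that
\[
\sup_x\norm{A^E_N(x)}\le N^Ce^{NL(\beta,A^E)}
\]
for all $N\ge2$ and all $E$ in the spectrum. In particular, the transfer matrices grow at most polynomially at critical energies.
\end{coro}

Condition \eqref{eq_avg} fails for almost every $\beta$. So, by Theorem \ref{thm_sharp}(i), the gap condition in H\"older estimates for typical frequencies cannot be dropped in the class of all analytic cocycles.

Finally, we state the limits of our optimality results. For $d=1$ the modulus is determined up to the two constants in $C\omega_\beta(\epsilon^c)$, so the best H\"older exponent under \eqref{eq_avg} is not identified. For $d\ge2$ we have determined the optimal log-H\"older exponent, but we do not claim that $\omega_\beta$ itself is optimal up to constants. The examples in Section \ref{sec_sharp} are singular cocycles, and we make no claim of optimality within the Schr\"odinger class.

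\end{document}
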